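\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=29mm]{geometry}
\usepackage{microtype}
\usepackage[authoryear,round]{natbib}
\setcitestyle{aysep={},notesep={, }}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\dhat}{\hat d}
\newcommand{\Bbar}{\bar B}

\title[Nonunique shortest paths and homogeneous $G$-spaces]{Nonunique shortest paths and the Finsler structure of homogeneous Busemann $G$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

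\begin{document}

\begin{abstract}
By a theorem of Berestovskii, every Busemann $G$-space with a transitive isometry group is a sub-Finsler manifold. Such a space has been expected to be a Finsler manifold, and this was known in dimensions two and three. We prove it in all dimensions, using only local uniqueness of shortest paths. The reason is a property of arbitrary sub-Finsler manifolds: If the distribution at a point is not the whole tangent space, then every small sphere about that point contains a point reached by two shortest paths, and even almost shortest paths cannot be chosen continuously. Abnormal minimizers, singular points and nonsmooth norms are allowed. Our argument plays a homotopy along unique shortest paths against a symmetry of the tangent cone. It also shows that properly sub-Finsler manifolds are not limits of manifolds with injectivity radius bounded from below, and that among nilmanifolds only tori carry a metric with a pole in the universal cover.
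\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $(X,d)$ be a metric space, with open and closed balls $B(o,r)$ and $\Bbar(o,r)$. Denote by $\Ccal(X)$ the space of continuous paths $c:[0,1]\to X$ with the supremum metric $d_\infty$. The \emph{defect} of a path is
\[
 e(c):=\sup_{s,t\in[0,1]}\Bigl(d\bigl(c(s),c(t)\bigr)-|s-t|\,d\bigl(c(0),c(1)\bigr)\Bigr)\ \ge 0 .
\]
The paths of defect zero are exactly the minimizing geodesics of constant speed, and we call them \emph{shortest paths}. For $o\in A\subseteq X$, a \emph{planner} at $o$ on $A$ is a continuous map $\sigma:A\to\Ccal(X)$ such that $\sigma(x)$ runs from $o$ to $x$ and $\sigma(o)$ is constant.

A \emph{$G$-space} in the sense of \citet{Bu55} is a complete locally compact length space in which shortest paths can be extended locally, and extensions are unique. The axioms imply that every point has a neighborhood any two points of which are joined by exactly one shortest path \citep[Section 2]{BHR11}. They were designed as a synthetic description of Finsler geometry, and a basic question is how far they force a Finsler structure. Here, as for Busemann, a Finsler metric is given by a continuous family of norms on the tangent spaces.

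The first case to understand is that of a transitive isometry group. There, the following larger class of metrics comes up. A \emph{sub-Finsler manifold} is a connected smooth $n$-manifold $M$ with a smooth vector bundle $E\to M$, a continuous family of norms $\|\cdot\|_x$ on its fibers, and a smooth bundle map $f:E\to TM$, such that the images of the sections of $E$ and their iterated Lie brackets span every tangent space. Its distance is
\[
 d(x,y):=\inf\left\{\int_0^1\|u(t)\|_{c(t)}\,dt\ :\ \dot c=f(u),\ c(0)=x,\ c(1)=y\right\},
\]
where $c$ is absolutely continuous and $u$ is an integrable section of $E$ along $c$. By the Chow--Rashevskii theorem, $d$ is a length metric inducing the manifold topology. The \emph{distribution} at $x$ is $D_x:=f(E_x)$. If $D_x=T_xM$ for all $x$, then $d$ is a Finsler distance.

Every homogeneous $G$-space is a sub-Finsler manifold, by the structure theorem of Berestovskii recalled in Lemma~\ref{lem:structure}. The expectation that it is always a Finsler manifold is stated by \citet[Section 1]{BHR11}, who report proofs in dimensions two and three. We are not aware of a proof in any higher dimension. Our first theorem settles the problem, and it does not need extendability of geodesics.

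\begin{maintheorem}\label{thm:main}
Let $X$ be a locally compact length space with a transitive isometry group. Suppose that some $o\in X$ is joined to every point of a neighborhood of $o$ by exactly one shortest path. Then $X$ is isometric to the quotient $G/H$ of a connected Lie group by a compact subgroup, equipped with a $G$-invariant Finsler metric. In particular, every homogeneous Busemann $G$-space is a Finsler manifold.
\end{maintheorem}

Homogeneity enters only through the structure theorem. The rest of the argument works in the following general setup:
\begin{equation}\label{eq:setup}
 (M,d)\ \mbox{\it is a sub-Finsler manifold, and $o\in M$ is a point with $D_o\ne T_oM$.}
\end{equation}
The rank of $D$ may vary, and the norms need be neither smooth nor strictly convex.

\begin{maintheorem}\label{thm:planner}
Under Setup~\eqref{eq:setup}, there is $\eta>0$ such that for every sufficiently small $r>0$, every planner at $o$ on $\Bbar(o,r)$ contains a path of defect greater than $\eta r$. In particular, on no neighborhood of $o$ can shortest paths from $o$ be selected continuously.
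\end{maintheorem}

Theorem~\ref{thm:planner} forces nonuniqueness somewhere near $o$. The next theorem says that no small neighborhood can be cut out without meeting it.

\begin{maintheorem}\label{thm:spheres}
Under Setup~\eqref{eq:setup}, the boundary of every sufficiently small open neighborhood of $o$ contains a point that is joined to $o$ by at least two shortest paths. In particular, every sufficiently small sphere about $o$ contains such a point.
\end{maintheorem}

The proofs in Section~\ref{sec:blowup} follow an idea of \citet{HL26}. To show that nonunique Fr\'echet means are dense, they observe that unique shortest paths assemble to a homotopy, and they apply this homotopy to a sphere that cannot be contracted. A small ball in $M$ is contractible, so here the sphere has to be found elsewhere. We find it in a space of almost shortest paths between two fixed points of the tangent cone. A symmetry of the cone acts on that space without fixed points, while a planner would contract it. By the Borsuk--Ulam theorem, these two facts are incompatible. It is essential to work with \emph{almost} shortest paths, because uniqueness does not pass to tangent cones. Section~\ref{sec:extensions} gives examples and applies the obstruction to Gromov--Hausdorff limits and to nilmanifolds.

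There are several lines of earlier work. First, Finsler structures on $G$-spaces have been constructed under additional differentiability or curvature assumptions; see \citet{Po98}, the references in \citet{BHR11}, and recently \citet{FG26a}. \citet{FG26b} prove that $G$-spaces with convex small balls are topological manifolds. Homogeneity does not supply such convexity: There are homogeneous $G$-spaces without any convex ball of positive radius \citep[Section 1]{BHR11}.

Second, for sub-Riemannian metrics it is known that the cut locus accumulates at the base point; see \citet{Ag98} and \citet[Chapter 12]{ABB20}. The general arguments known to us that produce two shortest paths use the exponential map and exclude abnormal minimizers; see \citet[Chapters 8 and 12]{ABB20} and \citet{BK22}. Theorem~\ref{thm:spheres} removes this hypothesis and allows arbitrary norms. Both generalizations are needed, since the structure theorem controls neither the norm nor the abnormal minimizers.

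Third, reflections are a standard way to exhibit pairs of equally long geodesics in nilpotent models, e.g., \citet{Sa06}. A general metric has no such symmetries, and our contribution is to show that the resulting nonuniqueness survives their loss. Theorem~\ref{thm:planner} is also reminiscent of the obstruction of \citet{Br83} to continuous stabilizing feedback. That obstruction concerns continuous vector fields, whereas we assume no continuity of velocities.

\section{Continuity, symmetry, and the topological obstruction}\label{sec:obstruction}

We begin with the standard fact behind Lemma~2.3 of \citet{HL26}.

\begin{lemma}\label{lem:continuity}
Let $K$ be a compact subset of a metric space $X$. Let $A\subseteq X\times X$ consist of pairs that are joined by exactly one shortest path, and suppose that these paths lie in $K$. Then the map $A\to\Ccal(X)$ assigning to a pair its shortest path is continuous.
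\end{lemma}

\begin{proof}
Let $(x_i,y_i)\to(x,y)$ in $A$. The corresponding paths are uniformly Lipschitz. By the Arzel\`a--Ascoli theorem, every subsequence has a uniformly convergent subsequence. Its limit has defect zero, so it is the shortest path from $x$ to $y$.
\end{proof}

For the rest of this section, $(Y,d)$ is a geodesic space in which closed balls are compact. Fix distinct points $p,q\in Y$, set $L:=d(p,q)$, and for $\theta\ge0$ let
\[
 \Pcal_\theta:=\{c\in\Ccal(Y):\ c(0)=p,\ c(1)=q,\ e(c)\le\theta\}.
\]
For $\theta\le L$, these paths stay in $\Bbar(p,2L)$. The next lemma uses the familiar shortening of a path in which longer and longer initial pieces are replaced.

\begin{lemma}\label{lem:contraction}
Let $\sigma$ be a planner at $p$ on $\Bbar(p,2L)$ all of whose paths have defect at most $\eta$. If $\eta\le\theta\le L$, then the inclusion $\Pcal_\theta\hookrightarrow\Pcal_{3\theta}$ is homotopic to a constant map.
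\end{lemma}

\begin{proof}
For $c\in\Pcal_\theta$ put $c_0:=c$, and for $0<\tau\le1$ put
\[
 c_\tau(t):=\begin{cases}\sigma\bigl(c(\tau)\bigr)(t/\tau)&\text{for }t\le\tau,\\ c(t)&\text{for }t\ge\tau.\end{cases}
\]
The map $(c,\tau)\mapsto c_\tau$ is continuous. At $\tau=0$ this holds because $\sigma(x)$ tends uniformly to the constant path as $x\to p$. Moreover, $c_1=\sigma(q)$ does not depend on $c$.

Since $d(p,c(\tau))\le\tau L+\theta$, for $s,t\le\tau$ we have
\[
 d\bigl(c_\tau(s),c_\tau(t)\bigr)\le\frac{|s-t|}{\tau}(\tau L+\theta)+\eta\le|s-t|L+2\theta .
\]
For $s,t\ge\tau$ the distance is at most $|s-t|L+\theta$. For $s\le\tau\le t$ we pass through $c(\tau)$ and add the two bounds. Hence $e(c_\tau)\le3\theta$.
\end{proof}

Call the pair $(p,q)$ \emph{obstructed} if $Y$ has an isometric involution $\iota$ with one of the following properties:
\begin{itemize}
\item[(a)] $\iota$ fixes $p$ and $q$, and no shortest path from $p$ to $q$ lies in its fixed point set;
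\item[(b)] $\iota$ exchanges $p$ and $q$, and it fixes no midpoint between them.
\end{itemize}
For a path $c$ from $p$ to $q$, set $(Tc)(t):=\iota(c(t))$ in case (a), and $(Tc)(t):=\iota(c(1-t))$ in case (b). Then $T$ is an isometric involution of every $\Pcal_\theta$, and it has no fixed point in $\Pcal_0$.

\begin{lemma}\label{lem:odd}
If $(p,q)$ is obstructed, then there are $0<\theta_0\le L$, $N\in\mathbb N$ and a continuous map $\varphi:\Pcal_{\theta_0}\to\R^N\setminus\{0\}$ with $\varphi(Tc)=-\varphi(c)$.
\end{lemma}

\begin{proof}
The set $\Pcal_0$ is nonempty and compact, so
\[
 4a:=\min_{c\in\Pcal_0}d_\infty(c,Tc)>0 .
\]
Choose $\gamma_1,\dots,\gamma_N\in\Pcal_0$ such that the open $a$-balls about them cover $\Pcal_0$.

Consider paths $c_k$ from $p$ to $q$ with $e(c_k)\to0$. A subsequence converges at all rational times. Because $d(c_k(s),c_k(t))\le|s-t|L+e(c_k)$, the limit extends to an element of $\Pcal_0$, and the convergence is uniform. Thus, for small $\theta_0$, every $c\in\Pcal_{\theta_0}$ satisfies $d_\infty(c,\gamma_i)<2a$ for some $i$. For this $i$,
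\[
 d_\infty(Tc,\gamma_i)\ge d_\infty(T\gamma_i,\gamma_i)-d_\infty(Tc,T\gamma_i)>2a .
\]
So the map with components $\varphi_i(c):=d_\infty(c,\gamma_i)-d_\infty(Tc,\gamma_i)$ has no zero.
\end{proof}

Together, the last two lemmas give the obstruction.

\begin{lemma}\label{lem:obstruction}
If $(p,q)$ is obstructed, then there is $\eta_0>0$ such that every planner at $p$ on $\Bbar(p,2L)$ contains a path of defect greater than $\eta_0$.
\end{lemma}

\begin{proof}
Take $\theta_0,N,\varphi$ from Lemma~\ref{lem:odd} and set $\eta_0:=3^{-N}\theta_0$. Suppose that some planner has all defects at most $\eta_0$. For $k=0,\dots,N$ we construct continuous maps
\[
 h_k:\Sph^k\to\Pcal_{3^k\eta_0}\quad\text{with}\quad h_k(-v)=Th_k(v).
\]
Let $h_0$ take the values $\gamma$ and $T\gamma$ for some $\gamma\in\Pcal_0$. If $k<N$, then $h_k$ is null-homotopic in $\Pcal_{3^{k+1}\eta_0}$ by Lemma~\ref{lem:contraction}. It therefore extends to the upper hemisphere of $\Sph^{k+1}$, and the rule $h_{k+1}(-v):=Th_{k+1}(v)$ extends it to the lower one. Now $\varphi\circ h_N:\Sph^N\to\R^N$ is odd and has no zero, contradicting the Borsuk--Ulam theorem.
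\end{proof}

\section{Blow-up and homogeneity}\label{sec:blowup}

Given integer \emph{weights} $1\le w_1\le\dots\le w_n$, define on $\R^n$
\[
 \delta_\lambda(x):=(\lambda^{w_1}x_1,\dots,\lambda^{w_n}x_n),\qquad\lambda\in\R\setminus\{0\}.
\]
A \emph{nilpotent model} is the sub-Finsler manifold $(\R^n,\dhat)$ defined by a fixed norm on $\R^m$ and by bracket generating vector fields
\begin{equation}\label{eq:model}
 \hat X_i=\sum_{j=1}^nP_{ij}\,\partial_j\quad(1\le i\le m),\qquad P_{ij}\circ\delta_\lambda=\lambda^{w_j-1}P_{ij},
\end{equation}
with polynomial coefficients. If $c$ solves $\dot c=\sum_iu_i\hat X_i(c)$, then $\delta_\lambda\circ c$ solves the same equation with the control $\lambda u$. Therefore
\begin{equation}\label{eq:dilation}
 \dhat(\delta_\lambda x,\delta_\lambda y)=|\lambda|\,\dhat(x,y),
\end{equation}
also for negative $\lambda$. Small closed balls about $0$ are compact, so by \eqref{eq:dilation} all closed balls are compact, and the model is a geodesic space.

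\begin{lemma}\label{lem:pair}
In a nilpotent model with $w_n\ge2$ there is a point $q$ such that $\dhat(0,q)=1/4$ and $(0,q)$ is obstructed.
\end{lemma}

\begin{proof}
\emph{Some weight is even.}
Let $w_j$ be even, and let $q$ be a point of the $j$-th coordinate axis with $\dhat(0,q)=1/4$. By \eqref{eq:dilation}, $\iota:=\delta_{-1}$ is an isometric involution. Its fixed point set $F$ is the subspace on which the coordinates of odd weight vanish, and it contains $0$ and $q$.

If $w_l$ is even, then $P_{il}\circ\iota=-P_{il}$, so $P_{il}$ vanishes on $F$. Let $x,x'$ lie in a fixed compact subset of $F$, and join them by a trajectory whose control has $L^1$-norm at most $2\dhat(x,x')$. This trajectory stays within Euclidean distance $O(\dhat(x,x'))$ of $x$. Along it we thus have $P_{il}=O(\dhat(x,x'))$ for all even $w_l$. Integrating gives
\[
 |x-x'|\le C\,\dhat(x,x')^2 .
\]
Consequently, every $\dhat$-Lipschitz path in $F$ has derivative zero and is constant. This proves (a).

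\emph{All weights are odd.}
Let $q$ be a point of the $n$-th coordinate axis with $\dhat(0,q)=1/4$. The polynomials $P_{ij}$ have weighted degree less than $w_n$, so they do not involve $x_n$. Hence translation by $q$ is an isometry. Since now $\delta_{-1}(x)=-x$, the map $\iota(x):=q-x$ is an isometric involution exchanging $0$ and $q$. Its only fixed point is $q/2$, and by \eqref{eq:dilation},
\[
 \dhat(0,q/2)=2^{-1/w_n}\,\dhat(0,q)>\tfrac12\,\dhat(0,q).
\]
So $q/2$ is not a midpoint, which proves (b).
\end{proof}

Distances between points close to $o$ depend only on a neighborhood of $o$. We may therefore assume that $E=M\times\R^m$, that $f(x,u)=\sum_iu_iX_i(x)$, and that the norms $\|\cdot\|_x$ are uniformly equivalent to the Euclidean norm. The following is the nilpotent approximation theorem. It holds at singular points as well as at regular ones.

\begin{lemma}[{\citealp{Be96}}]\label{lem:tangent}
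Under Setup~\eqref{eq:setup}, there are coordinates centered at $o$ and weights with $w_n\ge2$ such that the following hold.
\begin{enumerate}
\item[(i)] As $r\to0$, the fields $X_i^r:=r\,(\delta_{1/r})_*X_i$ converge in $C^1_{\mathrm{loc}}$ to bracket generating fields $\hat X_i$ of the form \eqref{eq:model}.
\item[(ii)] Near $o$, the distance $d(o,x)$ lies between two positive constant multiples of $\sum_j|x_j|^{1/w_j}$.
\item[(iii)] As $r\to0$, the distances $d_r(x,y):=r^{-1}d(\delta_rx,\delta_ry)$ converge, uniformly on compact sets, to the distance $\dhat$ defined by the $\hat X_i$ and the norm $\|\cdot\|_o$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the Euclidean norm on $\R^m$, see \citet[Sections 4, 5 and 7]{Be96} or \citet[Chapter 10]{ABB20}. Exactly $\dim D_o$ of the weights equal one, whence $w_n\ge2$. Assertion (i) does not involve the norm, and (ii) is unaffected by passing to equivalent norms.

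For general norms, (iii) is also known \citep{ALN23}, and we recall how it follows from the Euclidean case. The distance $d_r$ is defined by the fields $X_i^r$ and the norms $\|\cdot\|_{\delta_rx}$. Let $x,y$ range over a compact set. Nearly optimal controls from $x$ to $y$, for $d_r$ or for $\dhat$, are bounded in $L^1$. Their trajectories stay in a fixed compact set, by (ii) and \eqref{eq:dilation}. On compact sets, $\|u\|_{\delta_rx}/\|u\|_o\to1$ uniformly. Now apply such a control to the other system, starting at $x$. By (i) and Gronwall's inequality, the new trajectory ends at Euclidean distance $o(1)$ from $y$. By the Euclidean case of (iii) and the equivalence of norms, this gap has size $o(1)$ in both $d_r$ and $\dhat$. Thus $d_r\le\dhat+o(1)$ and $\dhat\le d_r+o(1)$, uniformly.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:planner}]
\emph{The constant.}
Apply Lemmas~\ref{lem:pair} and~\ref{lem:obstruction} to the model $(\R^n,\dhat)$ of Lemma~\ref{lem:tangent}. We obtain $0<\eta_0\le1$ such that every planner at $0$ on
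\[
 A:=\{x\in\R^n:\dhat(0,x)\le1/2\}
\]
contains a path of $\dhat$-defect greater than $\eta_0$. Set $\eta:=\eta_0/2$. By Lemma~\ref{lem:tangent}(ii), there is a compact set $K\subset\R^n$ that contains $A$ and, for all small $r$, the set $\delta_{1/r}(\Bbar(o,2r))$. By (iii), for all small $r$,
\begin{equation}\label{eq:close}
 |d_r-\dhat|\le\eta_0/4\quad\text{on }K\times K .
\end{equation}
In particular, $\delta_r(A)\subseteq\Bbar(o,r)$.

\emph{The rescaled planner.}
For such an $r$, suppose that $\sigma$ is a planner at $o$ on $\Bbar(o,r)$ with all defects at most $\eta r$. Its paths stay in $\Bbar(o,2r)$. Hence
\[
 \hat\sigma(x):=\delta_{1/r}\circ\sigma(\delta_rx),\qquad x\in A,
\]
is a planner at $0$ whose paths lie in $K$ and have $d_r$-defect at most $\eta$. By \eqref{eq:close}, their $\dhat$-defect is at most $\eta+2\eta_0/4=\eta_0$, a contradiction.

A continuous selection of shortest paths from $o$ is a planner with all defects zero. This gives the last assertion.
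\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spheres}]
\emph{The hypothetical homotopy.}
Choose $R>0$ such that $\Bbar(o,2R)$ is compact and lies in a chart, which we identify with $\R^n$. Every point of $\Bbar(o,R)$ is joined to $o$ by a shortest path, and all such paths stay in $\Bbar(o,R)$. Let $\Omega\subseteq B(o,R)$ be an open neighborhood of $o$, and suppose that every $x\in\partial\Omega$ is joined to $o$ by only one shortest path $\gamma_x$. By Lemma~\ref{lem:continuity}, $H(x,t):=\gamma_x(t)$ is a homotopy in $\R^n$ from the constant map $o$ to the inclusion of $\partial\Omega$.

\emph{The homotopy covers $\Omega$.}
Suppose that $H$ misses a point $y\in\Omega$. Then
\[
 \beta:\partial\Omega\to\Sph^{n-1},\qquad\beta(x):=\frac{x-y}{|x-y|},
\]
is null-homotopic. By Borsuk's homotopy extension theorem, it extends to $\bar\Omega$. Using the formula for $\beta$ outside $\Omega$, we obtain a continuous map $\R^n\to\Sph^{n-1}$ that has degree one on a large sphere about $y$. This is impossible.

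\emph{The contradiction.}
So every $y\in\Omega$ lies on some $\gamma_x$. Two shortest paths from $o$ to $y$, each continued along $\gamma_x$, would give two shortest paths from $o$ to $x$. Hence every point of $\Omega$ is joined to $o$ by exactly one shortest path. By Lemma~\ref{lem:continuity} these paths form a planner, contradicting Theorem~\ref{thm:planner}.

For the last assertion, take $\Omega=B(o,r)$.
\end{proof}

We now turn to homogeneous spaces. For the passage from local contractibility to Lie groups in the following result, see also \citet{HK15}.

\begin{lemma}[{\citealp{Ber88,Ber89}}]\label{lem:structure}
Let $X$ be a locally compact, locally contractible length space with a transitive isometry group. Then $X$ is isometric to a quotient $G/H$, with $G$ a connected Lie group and $H$ a compact subgroup, carrying the sub-Finsler distance defined by a $G$-invariant bracket generating subbundle $D\subseteq T(G/H)$ and a $G$-invariant norm on $D$.
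\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For small $r$, the ball $\Bbar(o,r)$ is compact, and each of its points is joined to $o$ by exactly one shortest path, which stays in the ball. By Lemma~\ref{lem:continuity}, these paths form a planner and contract the ball within itself. By homogeneity, $X$ is locally contractible, so Lemma~\ref{lem:structure} applies. The planner has all defects zero, so Theorem~\ref{thm:planner} forces $D_o=T_o(G/H)$. By invariance, $D$ is the whole tangent bundle.
\end{proof}

Shortest paths in a $G$-space also extend, but extendability of the tangent cone alone could not replace the argument above. Consider the $\ell^1$-product of the Heisenberg group with $\R$. Every shortest path in it extends to a minimizing line, by attaching suitable rays in the $\R$-direction at both ends. Yet this space is not Finsler.

\section{Examples, limits, and large scales}\label{sec:extensions}

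\subsection{Three models}
The Heisenberg group has weights $(1,1,2)$ and falls under case (a). The points reached from the origin by several shortest paths form the punctured vertical axis. So each sphere contains just two of them, and Theorem~\ref{thm:spheres} cannot be improved to a density statement.

The Grushin plane, with fields $\partial_1$ and $x_1\partial_2$, has weights $(1,2)$ at the origin, which is a singular point. No point is joined to the origin by more than two shortest paths. Thus the number two in Theorem~\ref{thm:spheres} is optimal.

The Martinet space, with fields $\partial_1$ and $\partial_2+x_1^2\partial_3$, has weights $(1,1,3)$ and falls under case (b). Its $x_2$-axis is an abnormal minimizer. Theorem~\ref{thm:spheres} applies nevertheless, and it applies to every smooth perturbation of these fields by terms of higher weighted order.

Setup~\eqref{eq:setup} is also necessary for Theorem~\ref{thm:planner}. If $D_o=T_oM$, then near $o$ the distance agrees in a chart with a norm distance up to a factor $1+o(1)$. Straight segments therefore form a planner on $\Bbar(o,r)$ with defects $o(r)$.

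\subsection{Fr\'echet means}
On a Riemannian manifold, measures supported in a sufficiently small ball have a unique Fr\'echet mean \citep{Af11}. Under Setup~\eqref{eq:setup}, no ball about $o$ has this property. Indeed, Theorem~\ref{thm:spheres} gives points $y$ arbitrarily close to $o$ with shortest paths $c,c'$ from $o$ to $y$ such that $c(t)\ne c'(t)$ for some $0<t<1$. By the triangle inequality,
\[
 (1-t)\,d(o,x)^2+t\,d(x,y)^2\ge t(1-t)\,d(o,y)^2\quad\text{for all }x,
\]
with equality at $x=c(t)$ and at $x=c'(t)$. So both points are means of the measure with mass $1-t$ at $o$ and mass $t$ at $y$.

\subsection{Gromov--Hausdorff limits}
Since Theorem~\ref{thm:planner} allows an error, it is stable under approximation of the space.

\begin{theorem}\label{thm:limits}
Let a complete sub-Finsler manifold $(M,o)$ be the pointed Gromov--Hausdorff limit of geodesic spaces $(Z_i,o_i)$ with compact closed balls. Suppose that, for some $\rho>0$ and all $i$, any two points of $B(o_i,\rho)$ are joined by exactly one shortest path. Then $D_o=T_oM$.
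\end{theorem}

\begin{proof}
Suppose not. Fix $r<\rho/10$ so small that Theorem~\ref{thm:planner} applies and that $\Bbar(o,10r)$ lies in a chart $\R^n$. On compact subsets of the chart, $d$ and the Euclidean metric are uniformly equivalent. Extend the metrics to $Z_i\sqcup M$ in such a way that $d(o_i,o)\le\varepsilon_i$, and every point of $\Bbar(o,5r)$ or $\Bbar(o_i,5r)$ lies within $\varepsilon_i$ of the other space, where $\varepsilon_i\to0$.

\emph{Continuous approximations.}
Triangulate $\R^n$ with mesh at most $1/i$, order the vertices, and keep the simplices that meet $\Bbar(o,r)$, together with their faces. Let $\alpha_i$ send each vertex to a point of $Z_i$ within distance $\varepsilon_i$. Extend $\alpha_i$ inductively over the skeleta: The segment from the first vertex $v$ of a simplex to a point $w$ of the opposite face goes to the shortest path from $\alpha_i(v)$ to $\alpha_i(w)$. If the images of the vertices of a $k$-simplex have mutual distances at most $\theta$, then by induction the image of the simplex lies within $k\theta$ of $\alpha_i(v)$. So for large $i$ the construction stays in $B(o_i,\rho)$, and it is continuous by Lemma~\ref{lem:continuity}. We obtain maps
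\[
 \alpha_i:\Bbar(o,r)\to Z_i\quad\text{with}\quad\sup_xd(\alpha_i(x),x)\to0 .
\]
Next, cover $\Bbar(o_i,3r)$ by finitely many balls of radius $1/i$ centered in it, and choose a point of $M$ within $\varepsilon_i$ of each center. Averaging these points in the chart with a subordinate partition of unity gives continuous maps
\[
 \beta_i:\Bbar(o_i,3r)\to\R^n\quad\text{with}\quad\sup_zd(\beta_i(z),z)\to0 .
\]

\emph{The planner.}
For $x\in\Bbar(o,r)$, let $\gamma_x$ be the shortest path from $\alpha_i(o)$ to $\alpha_i(x)$. For large $i$ it lies in $\Bbar(o_i,3r)$. In the chart, define
\[
 \sigma_i(x)(t):=\beta_i(\gamma_x(t))+(1-t)\bigl(o-\beta_i\alpha_i(o)\bigr)+t\bigl(x-\beta_i\alpha_i(x)\bigr).
\]
This is a planner at $o$, and $d(\sigma_i(x)(t),\gamma_x(t))\to0$ uniformly in $x$ and $t$. Hence its defects tend to zero uniformly, contradicting Theorem~\ref{thm:planner}.
\end{proof}

In particular, a sub-Finsler limit of complete Riemannian manifolds with a common positive lower bound on the injectivity radius is a Finsler manifold. No bound on curvature or dimension is required. We also obtain a version of Theorem~\ref{thm:main} without isometries.

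\begin{corollary}\label{cor:tangents}
Let $X$ be a $G$-space with a doubling measure $\mu$. If $X$ has a unique Gromov--Hausdorff tangent cone at $\mu$-almost every point, then at $\mu$-almost every point this cone is a finite-dimensional normed space.
\end{corollary}

\begin{proof}
By \citet[Theorem 1.2]{LD11}, a geodesic space with these two properties has a sub-Finsler Carnot group as its tangent cone at almost every point. Theorem~\ref{thm:limits}, applied to the rescalings of $X$, shows that the first layer of this group is its whole Lie algebra. So the group is abelian.
\end{proof}

\subsection{Nilmanifolds}
A closed nilmanifold that carries a metric without conjugate points is a torus; see \citet{CS86} and \citet{IK14}. Our obstruction needs the hypothesis at a single point only.

\begin{corollary}\label{cor:pole}
Let $\Gamma$ be a lattice in a simply connected nonabelian nilpotent Lie group $G$. For every smooth Riemannian metric on $\Gamma\backslash G$, every point has a conjugate point along some geodesic.
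\end{corollary}

\begin{proof}
Otherwise the exponential map at some point of the cover $G$ is a diffeomorphism. After conjugating $\Gamma$, we may assume that this point is the identity $1$. The shortest paths from $1$ then form a planner $\sigma$ on $G$ with all defects zero.

Identify $G$ with $\R^n$ by exponential coordinates adapted to its lower central series. By \citet{Pa83}, the associated graded group carries a left-invariant sub-Finsler Carnot distance $\dhat$ with $d(1,x)/\dhat(0,x)\to1$ as $x\to\infty$. This is a nilpotent model, and $w_n\ge2$ because $G$ is nonabelian. Cocompactness of $\Gamma$ gives $d(x,y)=d(1,x^{-1}y)+O(1)$. Moreover, as $r\to\infty$, the product $\delta_{1/r}\bigl((\delta_rx)^{-1}\delta_ry\bigr)$ converges locally uniformly to the product of $x^{-1}$ and $y$ in the graded group. Hence $r^{-1}d(\delta_rx,\delta_ry)\to\dhat(x,y)$ uniformly on compact sets.

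For $\dhat(0,x)\le1/2$ and large $r$, the paths $\delta_{1/r}\circ\sigma(\delta_rx)$ lie in a fixed compact set. They therefore form planners whose $\dhat$-defects tend to zero uniformly. This contradicts Lemmas~\ref{lem:pair} and~\ref{lem:obstruction}.
\end{proof}

\end{document}
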